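\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\LL}{\mathcal L}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\mm}{\mathbf m}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\allowdisplaybreaks

\title{Exact Free Energy of the Three-Dimensional Modular Model\\
from Quantum Cluster Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
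\maketitle

\begin{abstract}
We determine the free energy of the three-dimensional lattice model defined by the modular solution of the tetrahedron equation. For every real value $b>0$ of the modular parameter and almost all real spectral parameters, the free energy per site of the periodic cubic lattice converges. The limit is the Legendre transform of a hyperbolic volume with coefficient proportional to $(b+b^{-1})^2$, and it has a phase transition. The proof assumes nothing about the existence or analyticity of the limit. The upper bound comes from a Phragm\'en--Lindel\"of estimate for half of a layer. The lower bound comes from a logarithmically correlated Gaussian state on the quantum cluster algebra of flag minors.
\end{abstract}

\section{Introduction}

The tetrahedron equation \cite{Z80} is the local condition which makes the layer-to-layer transfer matrices of a three-dimensional lattice model commute. Many solutions are now available. Inoue, Kuniba, Sun, Terashima and Yagi \cite{IKSTY} showed that a large part of them come from one cluster transformation of the symmetric butterfly quiver. Its realization on $L^2(\R^3)$ is the modular $\mathcal R$, which contains the solution of Bazhanov, Mangazeev and Sergeev \cite{BMS08}.

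One looks for such solutions in the hope of solving the lattice models they define, and about this much less is known. Baxter \cite{B86} calculated the free energy of the Zamolodchikov model from its symmetry and a factorization of its transfer matrix, and Bazhanov and Baxter \cite{BB93} treated its generalization to more spin states. The method presupposes good analytic behaviour of the thermodynamic limit. For the modular model, Bazhanov, Kashaev, Mangazeev and Sergeev \cite{BKMS} recently announced a calculation along the same lines, with the details deferred. To our knowledge, no proof of such a formula has been published for an interacting, genuinely three-dimensional model. A basic difficulty is that the Boltzmann weights are not positive, so a lower bound has to exclude cancellations.

In this paper we compute the free energy of the modular model rigorously. Let $b>0$ and $\eta=(b+b^{-1})/2$, let $\Phi=\Phi_b$ be the non-compact quantum dilogarithm, and set
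\begin{gather}
\phi(y)=\Phi(0)^{-1}\e^{-\pi\ii(y+\ii\eta/2)^2/2}\,\Phi(y+\ii\eta/2),\label{phi}\\
W(x_0,x_1,x_2,x_3)=\int_\R \e^{2\pi\ii x_2z}\prod_{\epsilon,\epsilon'=\pm1}
\phi\Bigl(\frac{x_0}4+\frac{\epsilon x_1+\epsilon'x_3}2-\epsilon\epsilon'z\Bigr)\dd z.\label{W}
\end{gather}
Up to elementary factors, $W$ is the matrix element of $\mathcal R$ in the coordinate representation (Appendix~\ref{ap:R}). Put a real height $h$ on each site of a cubic lattice and write $\partial_i$ for the lattice differences. For an elementary cube, let $x_0=\partial_1\partial_2\partial_3h$, and let $x_1$, $x_2$, $x_3$ be the averages of $\partial_2\partial_3h$, $\partial_1\partial_3h$, $\partial_1\partial_2h$ over pairs of opposite faces. The partition function with spectral parameters $\lambda=(\lambda_1,\lambda_2,\lambda_3)$ is
\begin{equation}\label{Z}
Z_N(\lambda)=\int\prod_{\text{cubes}}W(x_0,\lambda_1+x_1,\lambda_2+x_2,\lambda_3+x_3)\dd h,
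\qquad h\colon(\Z/N\Z)^3\to\R .
\end{equation}
The integrand is unchanged when a function of one coordinate is added to $h$. We remove this freedom by requiring $h=0$ on the three coordinate axes, after which the integral converges absolutely. Up to the normalization and the signs of the $\lambda_i$, this is the interaction-round-a-cube model of \cite{BMS08,BKMS}.

Let $\Lambda(\beta)=-\int_0^\beta\log|2\sin u|\dd u$ be the Lobachevsky function. With
\[
e_0=(-1,1,-1),\qquad e_1=(1,1,1),\qquad e_2=(1,-1,-1),\qquad e_3=(-1,-1,1),
\]
define
\begin{equation}\label{f}
f(\lambda)=\min_{\substack{\beta_k\ge0\\ \beta_0+\dots+\beta_3=\pi}}\ \sum_{k=0}^3
\Bigl(\eta\beta_k\,e_k\cdot\lambda-\frac{4\eta^2}{\pi}\Lambda(\beta_k)\Bigr).
\end{equation}

\begin{Theorem}\label{th:main}
Let $b>0$ and $f_N(\lambda)=N^{-3}\log|Z_N(\lambda)|$.
\begin{itemize}\itemsep=0pt
\item[$(1)$] For every $\lambda\in\R^3$, one has $f_N(\lambda)\le f(\lambda)+O(N^{-1}\log N)$.
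\item[$(2)$] At the isotropic point, $Z_N(0)>0$ and $f_N(0)=-\frac{16\eta^2}{\pi}\Lambda(\frac\pi4)+O(N^{-1/3})$ for large $N$.
\item[$(3)$] For Lebesgue almost every $\lambda\in\R^3$, one has $\lim_{N\to\infty}f_N(\lambda)=f(\lambda)$.
\end{itemize}
\end{Theorem}

The function $f$ is real analytic and non-linear on a domain $\Omega$, which corresponds to the spherical triangles, and is linear on each of four complementary regions (Section~\ref{ss:f}). Thus the model has a phase transition on $\partial\Omega$. The corresponding division into regimes for the classical equations is due to Sergeev \cite{S09}. The formulas announced in \cite{BKMS} are also parametrized by a spherical triangle. We make no use of them and have not compared normalizations term by term. We treat only real $b$, and only the partition function \eqref{Z}, not the version with external fields. The exceptional null set in (3) allows for zeros of $Z_N$.

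The proof starts from the factorization of a layer into two halves, an idea which goes back to \cite{B86}. After a deformation by three real parameters, a half-layer becomes unitary at the four vertices of a tetrahedron. A harmonic majorant converts this into (1). To see that the bound is attained, we identify the half-layer at one vertex with a sequence of mutations of flag minors, and construct a trial state on the whole cluster algebra. The logarithms of the minors in this state grow with the exponent $b+b^{-1}$ familiar from Liouville theory \cite{DS11}. A sum over Fibonacci scales shows that the bound is sharp to first order at the vertex, and potential theory carries the sharpness to the other parameters. Integrability enters through the fact that the result of a sequence of quantum mutations does not depend on the path.

The paper is organized as follows. Section~\ref{s:pre} collects the properties of $W$ and $f$. Section~\ref{s:half} introduces the half-layer operators and proves the upper bound. Section~\ref{s:trial} constructs the trial state, and Section~\ref{s:low} completes the proof of Theorem~\ref{th:main}. Appendix~\ref{ap:R} relates $W$ to $\mathcal R$, and Appendix~\ref{ap:pot} recalls two estimates for superharmonic functions.

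Throughout, $N$ is large, $n=N^2$ and $\delta_N=N^{-1}\log N$. The letters $C$, $c$ denote positive constants independent of $N$, and $\doteq$ means equality up to a constant of modulus one. Scalar products are antilinear in the first argument.

\section{Boltzmann weights and the function $f$}\label{s:pre}

\subsection{Non-compact quantum dilogarithm}

We use the convention of \cite{IKSTY,FKV01} and the following standard facts. The function $\Phi$ is meromorphic, has neither zeros nor poles in $|\im z|<\eta$, and has a simple pole at $\ii\eta$ as its only pole on the line $\im z=\eta$. It tends to $1$ exponentially as $\re z\to-\infty$, uniformly in horizontal strips. Moreover,
\begin{gather}
\overline{\Phi(z)}=\Phi(\bar z)^{-1},\qquad \Phi(z)\Phi(-z)=\Phi(0)^2\e^{\pi\ii z^2},\qquad
\frac{\Phi(z-\ii b/2)}{\Phi(z+\ii b/2)}=1+\e^{2\pi bz},\label{Pp}\\
\int\Phi(x)\e^{2\pi\ii xy}\dd x\doteq\e^{-\pi\ii y^2}\Phi(y+\ii\eta),\label{Pf}
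\end{gather}
where the integral is along a horizontal line with $0<-\im y<\im x<\eta$. Put $\LL=\Phi'/(2\pi\ii\Phi)$. This function is real on $\R$ and satisfies
\begin{equation}\label{L}
\LL(z)-\LL(-z)=z,\qquad |\LL(z)-\max(\re z,0)|\le C\quad(|\im z|\le\eta/2).
\end{equation}
For real $y$ and $|\alpha|<\eta/2$, the function \eqref{phi} obeys
\begin{equation}\label{phib}
\overline{\phi(y+\ii\alpha)}=\phi(-y+\ii\alpha),\qquad
|\phi(y+\ii\alpha)|\le\frac{C\,\e^{-\pi(\eta/2+\alpha)|y|}}{\eta/2-|\alpha|}.
\end{equation}

\subsection{Decay of the weights}

The weight $W$ is symmetric under $x_1\leftrightarrow x_3$. Hence $Z_N$ is symmetric under $\lambda_1\leftrightarrow\lambda_3$.

The four arguments of $\phi$ in \eqref{W} are independent linear forms in $(z,x_0,x_1,x_3)$, and the sum of their absolute values is at least $2|x_1|$. Using \eqref{phib}, and shifting the contour to gain decay in $x_2$, we find a small $\kappa>0$ such that
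\begin{align}
|W|&\le C\e^{-c(|x_0|+|x_1|+|x_2|+|x_3|)} &&(|\im x_i|\le\kappa),\label{W1}\\
|W|&\le C_\theta\,\e^{-\theta\pi\eta|x_1|-c_\theta(|x_0|+|x_3|)} &&(x_i\in\R,\ 0<\theta<1).\label{W2}
\end{align}
If $h$ vanishes on the axes, each height is a sum of mixed second differences over distinct faces. So the integrand in \eqref{Z} is bounded by $\exp(CN^3-c\|h\|_\infty)$, locally uniformly for $|\im\lambda_i|\le\kappa$. Therefore $Z_N$ is holomorphic in this region, and
\begin{equation}\label{tail}
\int_{\|h\|_\infty>N^4}\ \prod_{\text{cubes}}|W|\dd h\le\e^{-cN^4}.
\end{equation}

\subsection{The function $f$}\label{ss:f}

For $\omega\in\R^3$, put $t_k=t_k(\omega)=\eta/4+e_k\cdot\omega/2$. Then $\sum t_k=\eta$, $\omega=\frac12\sum t_ke_k$, and
\begin{equation}\label{tk}
t_1+t_2=\eta/2+\omega_1,\qquad t_1-t_2=\omega_3+\omega_2,\qquad t_3-t_0=\omega_3-\omega_2 .
\end{equation}
Let $\TT$ be the tetrahedron where all $t_k\ge0$. With $\beta_k=\pi t_k/\eta$, the definition \eqref{f} reads
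\[
f(\lambda)=2\min_{\omega\in\TT}\bigl(\pi\omega\cdot\lambda-\VV(\omega)\bigr),\qquad
\VV(\omega)=\frac{2\eta^2}\pi\sum_k\Lambda(\beta_k).
\]
Both $\TT$ and $\VV$ are invariant under permutations of the coordinates and under changes of two signs. The sum $\sum\Lambda(\beta_k)$ is the total volume of the two ideal tetrahedra with angles $(\beta_1,\beta_2,\beta_0+\beta_3)$ and $(\beta_0,\beta_3,\beta_1+\beta_2)$, so $\VV$ is concave \cite{R94}. From $\Lambda(\beta)=\beta-\beta\log2\beta+O(\beta^3)$, we get
\begin{equation}\label{ent}
\VV(\omega)=-2\eta\sum_{i=1}^3t_i\log\frac{t_i}{\varepsilon}+O(\varepsilon^3),\qquad \varepsilon=t_1+t_2+t_3\to0 .
\end{equation}

Put $\ell_k=\exp(-\pi e_k\cdot\lambda/4\eta)$. Let $\Omega$ be the set of $\lambda$ for which each $\ell_k$ is smaller than the sum of the other three.

\begin{Lemma}\label{le:Om}
The set $\Omega$ is open and connected, contains $0$, and meets every line parallel to the $\lambda_1$-axis. For $\lambda\in\Omega$, the minimum in \eqref{f} is attained at an interior point. For $\lambda\notin\Omega$, one has $f(\lambda)=\pi\eta\min_ke_k\cdot\lambda$.
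\end{Lemma}

\begin{proof}
An interior point is critical if and only if the $\sin\beta_k$ are proportional to the $\ell_k$. This means that the $2\beta_k$ are the arcs of a cyclic quadrilateral with sides $\ell_k$, which exists exactly for $\lambda\in\Omega$. In particular $\Omega$ is a continuous image of the open simplex. By varying $\lambda_1$ alone we can achieve $\max(\ell_1,\ell_2)=\max(\ell_0,\ell_3)$, and then $\lambda\in\Omega$. If, say, $\ell_0\ge\ell_1+\ell_2+\ell_3$, then \eqref{ent} and the concavity of the logarithm show that all directional derivatives of the convex function in \eqref{f} at the vertex $\beta_0=\pi$ are non-negative.
\end{proof}

\begin{Remark}
For $\lambda\in\Omega$, the equations $\tan^2(\theta_i/2)=\e^{\pi\lambda_i/\eta}$ define the angles of a spherical triangle, and the minimizing $\beta_k$ are its linear excesses. The variational problem \eqref{f} is the one for domino tilings \cite{CKP01}. Consequently $f$ is $-(b+b^{-1})^2$ times the logarithmic Mahler measure of $\ell_0+\ell_1X+\ell_2Y-\ell_3XY$. These facts are not used below.
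\end{Remark}

\subsection{Harmonic majorants}

For $s\in\R$ and $|\alpha|\le\eta/2$, define
\begin{equation}\label{P}
P_s(x+\ii\alpha)=\min\{-\VV(\omega)-2\pi\omega_2x-\pi\omega_3s\mid\omega\in\TT,\ \omega_1=\alpha\}.
\end{equation}
The symmetry $\omega\mapsto(-\omega_2,\omega_1,-\omega_3)$ gives
\begin{equation}\label{fP}
f(\lambda)=2\min_{\alpha}\bigl(P_{\lambda_3}(\lambda_1/2+\ii\alpha)+\pi\lambda_2\alpha\bigr).
\end{equation}

\begin{Lemma}\label{le:P}
The function $P_s(w)$ is even, and
\[
P_s(x\pm\ii\eta/2)=-\pi\eta|x\pm s/2|,\qquad \bigl|P_s(x+\ii\alpha)+\pi\eta|x|\bigr|\le C(1+|s|).
\]
In the open strip it is harmonic, with $\partial_x^2P_s<0$ and $|\partial_xP_s|<\pi\eta$. Its gradient is bounded apart from logarithmic singularities at $w=\pm(-s/2+\ii\eta/2)$, locally uniformly in $s$. At these two points the outward normal derivative tends to $+\infty$.
\end{Lemma}

\begin{proof}
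By \eqref{tk} and $\Lambda(\pi-\beta)=-\Lambda(\beta)$, we have $P_s(w)=p(s/2+w)+p(s/2-w)$, where
\[
p(y+\ii\alpha)=\min_{t_1+t_2=\eta/2+\alpha}\Bigl\{-\frac{2\eta^2}\pi\bigl(\Lambda(\beta_1)+\Lambda(\beta_2)-\Lambda(\beta_1+\beta_2)\bigr)-\pi(t_1-t_2)y\Bigr\}.
\]
This equals $0$ for $\alpha=-\eta/2$ and $-\pi\eta|y|$ for $\alpha=\eta/2$. In between, put $\zeta=\exp(\pi(y+\ii\alpha+\ii\eta/2)/\eta)$. The minimum is attained where $\sin\beta_1/\sin\beta_2=|\zeta|$, that is, at $\beta_1=\arg(1+\zeta)$. Differentiation gives
\[
(\partial_y-\ii\partial_\alpha)p=2\eta\ii\log\bigl(\zeta^{1/2}+\zeta^{-1/2}\bigr).
\]
The estimate for $P_s+\pi\eta|x|$ follows from \eqref{P}, and the remaining claims from this formula.
\end{proof}

Since $P_s(\ii\alpha)$ and $P_0(x+\ii\alpha)$ are even and convex in $\alpha$, formula \eqref{fP} yields
\begin{equation}\label{f1}
f(\mu,0,0)=f(0,0,\mu)=2P_0(\mu/2)=2P_\mu(0).
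\end{equation}

Next let $\lambda_3=s$ be real and $|\im\lambda_1|,|\im\lambda_2|\le\kappa$. For $|\im w|\le(\eta-|\im\lambda_1|)/2$, put
\begin{equation}\label{E}
E(w)=P_s\bigl(\overline{w+\lambda_1/2}\bigr)+P_s(w-\lambda_1/2)-2\pi\im(\lambda_2w),\qquad
\hat f(\lambda)=\min_y\max_xE(x+\ii y).
\end{equation}

\begin{Lemma}\label{le:fh}
The function $\hat f$ equals $f$ on $\R^3$ and is $\frac12$-H\"older in $(\lambda_1,\lambda_2)$, locally uniformly. It is harmonic in each of $\lambda_1$ and $\lambda_2$ on a neighbourhood of $\Omega$. For real $\lambda_2$, it is harmonic in $\lambda_1$ on $0<\im\lambda_1<\kappa$.
\end{Lemma}

\begin{proof}
For real $\lambda$, the function $E(x+\ii y)$ is even and concave in $x$, so $\hat f=f$ by \eqref{fP}. The H\"older property follows from Lemma~\ref{le:P}.

Inside its strip, $E$ is the real part of a function holomorphic in $(w,\lambda_1,\lambda_2)$, and $E_{xx}=-E_{yy}<0$. If the minimizing $y$ is interior, then $\hat f$ is the value of $E$ at a non-degenerate critical point. Such a point persists when $\lambda$ is perturbed and still realizes the minimax. So $\hat f$ is locally the real part of a holomorphic function of $(\lambda_1,\lambda_2)$. By Lemma~\ref{le:Om}, this applies for $\lambda\in\Omega$.

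Suppose that $\lambda_2$ is real and $\lambda_1$ is not. At an end of the $y$-interval, exactly one argument of $P_s$ in \eqref{E} lies on the boundary of the strip. That term has slopes $\pm\pi\eta$ and the other has a smaller slope, so the unique maximum in $x$ is at the singular point. As $y$ approaches the end, the maximizing point tends to the singular point, and the outward derivative of $\max_xE$ tends to $+\infty$. Hence the minimizing $y$ is again interior.
\end{proof}

\section{Half-layer operators}\label{s:half}

\subsection{Factorization of a layer}

On $L^2(\R)$, let $\hat q=z$ and $\hat p=(2\pi\ii)^{-1}\partial_z$. For $x\in\R^2$, put $D(x)=\e^{2\pi\ii(x_2\hat q-x_1\hat p)}$, so that
\[
(D(x)\psi)(z)=\e^{2\pi\ii x_2(z-x_1/2)}\psi(z-x_1),\qquad D(x)D(y)=\e^{\pi\ii\,x\wedge y}D(x+y),
\]
where $x\wedge y=x_2y_1-x_1y_2$. With $F_s(z)=\phi(s/2+z)\phi(s/2-z)$, the definition \eqref{W} becomes
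\begin{equation}\label{WF}
W(x_0,x_1,x_2,x_3)=\langle F_{x_3-x_0/2},D(x_1,x_2)F_{x_3+x_0/2}\rangle .
\end{equation}
For $\omega$ in the interior of $\TT$, we introduce the deformation
\[
F^\omega_s(z)=\e^{2\pi\omega_2z+\pi\omega_3s}F_s(z+\ii\omega_1).
\]
With $\delta=\min_kt_k(\omega)$, formulas \eqref{phib} and \eqref{tk} give
\begin{equation}\label{Fb}
|F^\omega_s(z)|\le C\delta^{-2}\e^{-\pi\delta(|s|+2|z|)}.
\end{equation}

Let $h(i,j)$ be heights on a rectangle in $\Z^2$. For a plaquette $v$, put $s_v=\partial_1\partial_2h$ and $\xi_v=(\partial_2h,\partial_1h)$, each first difference being averaged over two parallel edges of $v$. Define
\[
\Psi^\omega_h=\bigotimes_vD(\xi_v)F^\omega_{s_v}.
\]
The sums $\sum s_v$ and $\sum\xi_v$ depend only on the boundary values of $h$. The same is true of $\mathcal J(h,h')=\sum\xi_v(h)\wedge\xi_v(h')$, because each term is the signed area of the image of $v$ under $(h,h')$. If $h$ and $h'$ are periodic, $\mathcal J(h,h')=0$.

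For boundary values $g$ on the square $[0,N]^2$, the \emph{half-layer operator} is
\[
A_g^\omega\colon L^2\bigl(\R^{(N-1)^2}\bigr)\to L^2(\R^n),\qquad A^\omega_g\psi=\int\psi(h)\Psi^\omega_h\dd h,
\]
where the integral is over the interior heights. We omit $\omega$ when it is $0$. The interior heights are related to $(N-1)^2$ of the $s_v$ by a change of variables with Jacobian one, so $A_g^\omega$ is Hilbert--Schmidt by \eqref{Fb}.

We call $\gamma(i,j)=\gamma'(i)+\gamma''(j)$ a \emph{gauge function}. It has $s_v(\gamma)=0$, and
\begin{equation}\label{gauge}
\Psi^\omega_{h+\gamma}=\e^{\pi\ii\mathcal J(h,\gamma)}D_\gamma\Psi_h^\omega,\qquad D_\gamma=\bigotimes_vD(\xi_v(\gamma)).
\end{equation}
Hence $\|A^\omega_{g+\gamma}\|=\|A_g^\omega\|$. By adding a gauge function we can make $g$ vanish on the left and bottom sides. Alternatively we can make it \emph{centered}, meaning $\sum\xi_v=0$. The \emph{mean spin} $s=n^{-1}\sum s_v$ is not affected.

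Let $g$ be centered and $\psi$ a unit vector. Write a point of $\R^n$ as $w\mathbf 1+z^\perp$, where $\mathbf 1=(1,\dots,1)$, and define the vector-valued function
\[
Q(w)=n^{1/4}(A_g\psi)(w\mathbf 1+\cdot\,)\in L^2(\mathbf 1^\perp).
\]
Since $\sum\xi_v=0$, we have $(A^\omega_g\psi)(z)=\e^{\pi n\omega_3s+2\pi\omega_2\sum z_v}(A_g\psi)(z+\ii\omega_1\mathbf 1)$. Therefore
\begin{equation}\label{AQ}
\|A_g^\omega\psi\|^2=\int_\R\e^{2\pi n(2\omega_2x+\omega_3s)}\|Q(x+\ii\omega_1)\|^2\dd x .
\end{equation}
In particular, $Q$ is holomorphic for $|\im w|<\eta/2$ and decays exponentially in closed substrips.

Consider one layer of cubes whose bottom and top carry centered boundary values $g$ and $g'$. Let $T_{g,g'}(\lambda_1,\lambda_2)$ be the operator on the interior heights with kernel $\prod W(x_0,\lambda_1+x_1,\lambda_2+x_2,x_3)$. For real $\lambda_1$, $\lambda_2$, formula \eqref{WF} shows that it is $\e^{\pi\ii\mathcal J(g,g')}A_g^*D(\lambda_1,\lambda_2)^{\otimes n}A_{g'}$. Thus
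\begin{equation}\label{TQ}
\langle\psi,T_{g,g'}(\lambda_1,\lambda_2)\psi'\rangle\doteq\int_{\R+\ii y}\e^{2\pi\ii n\lambda_2w}
\bigl\langle Q\bigl(\overline{w+\lambda_1/2}\bigr),Q'(w-\lambda_1/2)\bigr\rangle\dd w .
\end{equation}
By analytic continuation, this also holds for the complex $\lambda$ and the interior values of $y$ in \eqref{E}.

\subsection{Half-layer with free boundary}

For the rectangle $[0,L]\times[0,M]$, define an operator on $L^2(\R^{LM})$ by
\[
U^\omega_{L,M}\psi=\int\psi(h)\Psi_h^\omega\dd h,
\]
where $h$ vanishes on the left and bottom sides and all other heights are integrated. We use the $s_v$ as integration variables, and label a plaquette by its lower left corner. Put
\[
m_{\sigma,\sigma'}(x)=\e^{2\pi\sigma x}\Phi(x+\ii\sigma+\ii\sigma').
\]
By \eqref{L}, $|m_{\sigma,\sigma'}|\le\e^{C(\sigma+\sigma')}$ on $\R$ for $\sigma,\sigma'\ge0$ with $\sigma+\sigma'\le\eta/2$.

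A \emph{Weyl system} is a finite family of self-adjoint operators with scalar commutators whose exponentials obey the Weyl relations. We write $\{A,B\}=2\pi\ii[A,B]$, so that $\{\hat p,\hat q\}=1$. For real linear combinations $A$, $B$ of the family, $\Phi(A)$ preserves the smooth (Schwartz) vectors, and on them
\begin{equation}\label{Ad}
\Phi(A)^{-1}B\,\Phi(A)=B+\{B,A\}\LL(A).
\end{equation}

\begin{Lemma}\label{le:U}
If a rectangle is cut into two, the norm of $U^\omega$ is at most the product of the norms for the two pieces. Up to unitary factors on the left and right,
\begin{equation}\label{Uprod}
U^\omega_{L,M}=\prod_{i,j}m_{t_1,t_2}(X_{ij})\,m_{t_1+t_2,t_3}(Y_{ij}),
\end{equation}
where $(i,j)$ increases lexicographically from left to right. The $X_{ij}$, $Y_{ij}$ form a non-degenerate Weyl system whose non-zero brackets are, up to antisymmetry,
\begin{equation}\label{XY}
\{X_{ij},Y_{ij}\}=\{Y_{ij},X_{i+1,j}\}=1,\qquad \{Y_{ij},Y_{i+1,l}\}=-\{Y_{ij},Y_{il}\}=1\quad(l>j).
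\end{equation}
\end{Lemma}

\begin{proof}
Let $h_1$ be the heights on the left or lower piece. On the other piece, $h=\gamma+h_2$, where the gauge function $\gamma$ is determined by $h_1$ and $h_2$ vanishes on the left and bottom sides. By \eqref{gauge}, $U^\omega$ is the composition of multiplication by a phase, $1\otimes U^\omega$, the unitary operator acting as $D_{\gamma(h_1)}$, and $U^\omega\otimes1$. This proves the first claim.

The kernel of $U^\omega_{1,1}$ is $(D(s/2,s/2)F_s^\omega)(z)$. By \eqref{phi} and \eqref{tk} it equals, up to a constant phase,
\[
m_{t_1,t_2}(z)\cdot\e^{-\pi\ii y^2+2\pi t_3y}\Phi(y+\ii\eta-\ii t_1-\ii t_2)\cdot\e^{\pi\ii s^2/4},\qquad y=s-z .
\]
By \eqref{Pf}, the middle factor is $\doteq\int m_{t_1+t_2,t_3}(x)\e^{2\pi\ii xy}\dd x$. Hence
\[
U^\omega_{1,1}\doteq m_{t_1,t_2}(\hat q)\,m_{t_1+t_2,t_3}(-\hat p)\,\e^{\pi\ii\hat q^2/4}.
\]
For a general rectangle, $\xi_{ij}=\bigl(\sum_{i'<i}s_{i'j},\sum_{j'<j}s_{ij'}\bigr)+(s_{ij},s_{ij})/2$. So, up to multiplication by a phase on the right, $U^\omega_{L,M}=\prod_vG_v\,m_{t_1,t_2}(\hat q_v)m_{t_1+t_2,t_3}(-\hat p_v)$, where $G_{ij}$ is the operator $D\bigl(\sum_{i'<i}\hat q_{i'j},\sum_{j'<j}\hat q_{ij'}\bigr)$ acting on the factor $(i,j)$.

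Move all the $G_v$ to the left and call their product $G$. This gives \eqref{Uprod}, where $X_v=\hat q_v$ and $Y_v$ is $-\hat p_v$ conjugated by the $G_{v'}$ with $v'>v$. The canonical pairs $q_v=G^{-1}\hat q_vG$, $p_v=G^{-1}\hat p_vG$ satisfy
\[
X_{ij}=q_{ij}-q_{i-1,j}\quad(q_{-1,j}=0),\qquad Y_{ij}=-p_{ij}+\sum_{j'<j}X_{ij'},
\]
and \eqref{XY} follows.
\end{proof}

At the vertex $t_1=t_2=t_3=0$ of $\TT$, the product \eqref{Uprod} is the unitary operator $\prod\Phi(X_v)\Phi(Y_v)$. Let $\widehat X_v$ denote $u^{-1}X_vu$, where $u$ is the part of this product standing to the right of $\Phi(X_v)$, and define $\widehat Y_v$ in the same way.

\begin{Lemma}\label{le:var}
For any Weyl system with the brackets \eqref{XY}, and with expectations taken in any smooth unit vector $\psi$,
\[
\log\|U^\omega_{L,M}\|\ge-2\pi\sum_v\bigl\langle t_1\LL(-\widehat X_v)+t_2\LL(\widehat X_v)+(t_1+t_2)\LL(-\widehat Y_v)+t_3\LL(\widehat Y_v)\bigr\rangle .
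\]
\end{Lemma}

\begin{proof}
Let $\omega(\zeta)$ have coordinates $(\zeta t_1,\zeta t_2,\zeta t_3)$. The operator $U^{\omega(\zeta)}_{L,M}$ is holomorphic in $\zeta$ for $0<\re\zeta\le1$. For real $\omega$ and $\nu$,
\[
F_s^{\omega+\ii\nu}\doteq\e^{2\pi\omega_2\nu_1+\pi\ii\nu_3s}D(\nu_1,\nu_2)F_s^\omega .
\]
So the subharmonic function $\log\|U^{\omega(\zeta)}\|$ is the sum of a function of $\re\zeta$ and the harmonic function $2\pi LM\re\omega_2(\zeta)\im\omega_1(\zeta)$. Hence it is convex on $(0,1]$. Its upper limit at $0$ is non-positive by the bound on $m_{\sigma,\sigma'}$.

Let $\Pi(\zeta)$ be the product \eqref{Uprod} for $\omega(\zeta)$, formed with the given Weyl system. By the Stone--von Neumann theorem, its norm is $\|U^{\omega(\zeta)}\|$. Thus
\[
\log\|U^\omega\|\ge\zeta^{-1}\log\|\Pi(\zeta)\psi\|,\qquad0<\zeta\le1 .
\]
Let $\zeta\to0$ and use $\partial_\zeta m_{\zeta\sigma,\zeta\sigma'}(x)|_{\zeta=0}=-2\pi\Phi(x)(\sigma\LL(-x)+\sigma'\LL(x))$. The product rule applies because the factors are uniformly bounded, are differentiable on smooth vectors, and preserve them at $\zeta=0$.
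\end{proof}

\begin{Lemma}\label{le:A}
If $t_k(\omega)\ge\eta/2$ for some $k$, and $\delta=\min_lt_l(\omega)>0$, then for all $g$,
\[
\|A_g^\omega\|\le(C/\delta)^{6N}\e^{Cn(\eta-t_k)}.
\]
\end{Lemma}

\begin{proof}
Let $k=0$ and let $g$ vanish on the left and bottom sides. The interior heights are then the variables of $U^\omega_{N-1,N-1}$. The operator $A^\omega_g$ multiplies $\psi(h)$ by the tensor product of the vectors on the $2N-1$ plaquettes of the last row and column, and then applies $U^\omega_{N-1,N-1}\otimes1$. The claim follows from \eqref{Fb} and \eqref{Uprod}.

The reflection $i\mapsto N-i$ combined with complex conjugation replaces $\omega$ by $(-\omega_1,\omega_2,-\omega_3)$. The half-turn of the square combined with $z_v\mapsto-z_v$ replaces it by $(-\omega_1,-\omega_2,\omega_3)$. These maps preserve $\sup_g\|A_g^\omega\|$ and generate a group transitive on the vertices of $\TT$.
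\end{proof}

\subsection{Upper bound}

\begin{Proposition}\label{pr:Q}
Let $g$ be centered with bounded mean spin $s$, and let $\theta=1-1/N$. Then
\[
n^{-1}\log\|Q(w)\|\le\theta P_s(w)+C\delta_N\qquad(|\im w|\le\theta\eta/2).
\]
\end{Proposition}

\begin{proof}
By Lemma~\ref{le:A}, $\|A^\omega_g\|\le\e^{Cn\delta_N}$ whenever $\omega$ is within $c/N$ of one of the points $\theta\eta e_k/2$. Integrate \eqref{AQ} over $\omega_1$ in this range and apply the mean value inequality to $\|Q\|^2$ on discs of radius $c/N$. We obtain
\[
n^{-1}\log\|Q(x\pm\ii\theta\eta/2)\|\le-\theta\pi\eta|x\pm s/2|+C\delta_N .
\]
By the gradient bound in Lemma~\ref{le:P}, this is the claim on the two boundary lines. The difference $n^{-1}\log\|Q\|-\theta P_s$ is subharmonic and grows at most linearly, so the Phragm\'en--Lindel\"of principle completes the proof.
\end{proof}

\begin{Proposition}\label{pr:up}
One has $f_N(\lambda)\le\hat f(\lambda)+C\delta_N$, locally uniformly on the domain of $\hat f$. In particular, Theorem~{\rm\ref{th:main}\,(1)} holds.
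\end{Proposition}

\begin{proof}
Regard $h$ in \eqref{Z} as a function of $(i,j,k)\in[0,N]^3$, and absorb $\lambda_3$ by adding $\lambda_3(i-N/2)(j-N/2)$ to it. Fix the heights on the vertical walls. Each level $k$ then has centered boundary values $g_k$ with mean spin $\lambda_3$. The integral over the other heights is $\Tr\prod_kT_{g_k,g_{k+1}}(\lambda_1,\lambda_2)$.

In \eqref{TQ}, take $y$ within $C/N$ of the minimizer in \eqref{E}, in such a way that Proposition~\ref{pr:Q} applies to both factors. Since $E$ decreases linearly in $|x|$ at infinity, we get $\|T\|\le\e^{n(\hat f+C\delta_N)}$. For two of the $N$ layers we use instead $\|T\|_{\rm HS}\le C^n$, which follows from \eqref{W1}. So the trace is at most $\e^{N^3(\hat f+C\delta_N)}$ in modulus. By \eqref{tail}, we may restrict each of the at most $2N^2$ wall heights to $[-N^4,N^4]$. The integration over them costs a factor $\e^{CN^3\delta_N}$.
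\end{proof}

\section{Trial state from quantum cluster algebra}\label{s:trial}

Let $\tau=(1+\sqrt5)/2$. The aim of this section is the following bound.

\begin{Theorem}\label{th:U}
For all $N\ge1$ and all $\omega$ in the interior of $\TT$,
\[
N^{-2}\log\|U^\omega_{N,N}\|\ge-2\eta\,(2t_1+3t_2+2t_3)\log\tau .
\]
\end{Theorem}

Note that $\tau^{-2}+\tau^{-3}+\tau^{-2}=1$. By \eqref{ent}, the right-hand side is $-\VV(\omega)+O(\varepsilon^3)$ on the ray
\begin{equation}\label{ray}
(t_1,t_2,t_3)=\varepsilon(\tau^{-2},\tau^{-3},\tau^{-2}).
\end{equation}

\subsection{Mutations of flag minors}

Fix a large integer $R$. For $S\subset[1,R]$, we abbreviate $S\cup\{p,q\}$ to $Spq$, and so on. Two subsets are \emph{weakly separated} \cite{LZ98} if they can be named $I$, $I'$ so that $|I|\ge|I'|$ and no element of $I'\setminus I$ lies between two elements of $I\setminus I'$. We recall three results.

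(a) The maximal weakly separated collections are clusters in the cluster algebra of flag minors \cite{LZ98,Sc06,OPS15}. Write the exchange binomial at a mutable set $K$ as $M_K^++M_K^-$ according to the orientation of the quiver. In additive variables $a_I$, with $a_\varnothing=0$, put $y_K=a(M_K^+)-a(M_K^-)$. If $p<q<r$ and a cluster contains $Sp$, $Sr$, $Spq$, $Sqr$ and one of $Spr$, $Sq$, then a mutation exchanges the last two sets, and
\begin{equation}\label{yS}
y_{Spr}=-y_{Sq}=a_{Spq}+a_{Sr}-a_{Sp}-a_{Sqr}.
\end{equation}
The intervals form a cluster, which we take as the initial one. In terms of
\[
u_{pr}=a_{[p,r]}+a_{[p+1,r-1]}-a_{[p,r-1]}-a_{[p+1,r]}\qquad(p<r),
\]
its quiver is given by $y_{[p,r]}=u_{p,r+1}-u_{p-1,r}$ for $1<p\le r<R$.

(b) Two maximal weakly separated collections are connected by mutations, through such collections, which keep all their common members \cite{OS17}. (This is stated there for positroids, which cover the present case by \cite{OPS15}.)

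(c) Suppose that a sequence of mutations restores the $c$-vectors up to a permutation. Let $c_1,\dots,c_l$ be the $c$-vectors at the mutated vertices and $\epsilon_1,\dots,\epsilon_l$ their signs. Then, for the quantized initial $y$-variables,
\[
\Phi(\epsilon_l\,c_l\cdot y)^{\epsilon_l}\cdots\Phi(\epsilon_1\,c_1\cdot y)^{\epsilon_1}=1 .
\]
This is the quantum dilogarithm identity in tropical form \cite[Section~4]{KN11}, see also \cite{FG09}. It depends only on the commutation relations of the $y_K$, which are those in \eqref{comp} below. The function $\Phi_b$ of \cite{KN11} is our $\Phi^{-1}$.

We quantize a cluster by a Weyl system $(a_I)$ such that
\begin{equation}\label{comp}
\{y_K,a_I\}=\delta_{KI}\qquad\text{for all mutable }K .
\end{equation}
The mutation $K\to K'$ replaces $a_K$ by
\begin{align}
a_{K'}&=\Phi(y_K)^{-1}\bigl(a(M_K^-)-a_K\bigr)\Phi(y_K)=\Phi(-y_K)\bigl(a(M_K^+)-a_K\bigr)\Phi(-y_K)^{-1}\label{mut}\\
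&=a(M_K^\mp)-a_K+\LL(\pm y_K).\label{mutL}
\end{align}
These equalities follow from \eqref{Pp} and \eqref{Ad}. The new family is again a Weyl system satisfying \eqref{comp}, as in \cite{BZ05}, and has the same smooth vectors.

\begin{Lemma}\label{le:path}
A quantization of the initial cluster determines an operator $a_I$ for every $I\subset[1,R]$, such that every maximal weakly separated collection is quantized by the $a_I$ and \eqref{mut} holds for every mutation between such collections.
\end{Lemma}

\begin{proof}
Consider a closed path of such mutations from the initial cluster. At each step, use the first or the second form in \eqref{mut} according to whether the $c$-vector is positive or negative. The final operators are then linear combinations of the initial ones, conjugated by the product in (c).

The initial $y_K$ are linearly independent, so the corresponding classical variables $M_K^+/M_K^-$ can all be sent to $0$. Our choice of signs selects the dominant term of each exchange relation in this limit. Hence the linear combination attached to a set is the exponent of the dominant Laurent monomial of its minor. So the linear combinations return to the initial ones, and with them the $c$-vectors. By (c), the operators return as well. Thus the quantization of a collection does not depend on the path. By (b), $a_I$ does not depend on the collection containing $I$.
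\end{proof}

\subsection{Gaussian state}

The $u_{pr}$ and the $a_{\{q\}}$ form a basis of the space spanned by the initial variables. To $u=u_{pr}$ attach the level $\rho=r-p$ and the position $x=p+r$. Let $(\mathsf C_{\rho\rho'})$ be the Cartan matrix of type $A_{R-1}$, and set
\begin{equation}\label{uu}
\{u,u'\}=\tfrac12\mathsf C_{\rho\rho'}\sgn(x'-x).
\end{equation}
These are the relations of lattice chiral bosons, as in \cite{FV93}. For $K=[p,r]$, the bracket $\{y_K,u'\}$ is $-1$ for $u'=u_{p-1,r},u_{p,r+1}$, is $1$ for $u'=u_{pr},u_{p-1,r+1}$, and is $0$ otherwise. This is the coefficient of $a_K$ in $u'$. Since the $y_K$ are independent, we can choose the brackets with the $a_{\{q\}}$ so that $\{y_K,a_{\{q\}}\}=\delta_{K,\{q\}}$. Then \eqref{comp} holds.

Let $\vartheta$ run over the odd multiples of $\pi/2R$ in $(0,\pi)$, and put
\[
\Theta(d)=\frac1{4\pi R}\sum_\vartheta\cot\frac\vartheta2\;\e^{\ii d\vartheta}.
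\]
This function is positive semidefinite. We have $\cot\frac\vartheta2\,(\sin(d+1)\vartheta-\sin d\vartheta)=\cos(d+1)\vartheta+\cos d\vartheta$ and $\sum\cos d\vartheta=0$ for integers $0<d<2R$. Therefore
\[
\Theta(d)-\Theta(-d)=\frac{\ii}{2\pi}\sgn d\quad(|d|<2R).
\]
Also $\Theta(0)=(2\pi^2)^{-1}\log R+O(1)$. Define
\[
\langle uu'\rangle=\tfrac12\mathsf C_{\rho\rho'}\Theta(x-x')+\delta_{uu'} .
\]
This Hermitian form is positive definite and reproduces the commutators \eqref{uu}. We extend it to the $a_{\{q\}}$, with the prescribed imaginary part and with diagonal entries so large that it stays positive. Such a form is the vacuum two-point function of a Weyl system of linear combinations of creation and annihilation operators. We take this system as the quantization of the initial cluster.

From now on $\langle\,\cdot\,\rangle$ is the expectation in the vacuum $|0\rangle$, and $\bar a_I=\langle a_I\rangle$. We have $\bar a_I=0$ for intervals, $\langle y_K^2\rangle\le C$ in the initial cluster, and
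\begin{equation}\label{eu}
\bigl\langle\e^{2\pi bu_{pr}}\bigr\rangle=\e^{2\pi^2b^2(\Theta(0)+1)}\le CR^{b^2}.
\end{equation}
All constants in this section are independent of $R$.

\begin{Proposition}\label{pr:tr}
There is $\Gamma=\frac\eta\pi\log R+O(1)$ with the following properties.
\begin{itemize}\itemsep=0pt
\item[$(1)$] $\bar a_{Spr}+\bar a_S-\bar a_{Sp}-\bar a_{Sr}\le\Gamma$ for all $S$ and distinct $p,r\notin S$.
\item[$(2)$] $|\bar a_I|\le C_k\Gamma$ if $|I|\le k$.
\item[$(3)$] $|\bar a_I|\le C_d$ if $I$ has diameter at most $d$.
\end{itemize}
\end{Proposition}

\begin{proof}
(1) For any $\psi\in L^2(\R)$, the following equality holds in $[0,\infty]$:
\begin{equation}\label{form}
\|\e^{\pi b\hat p}\Phi(\hat q)\psi\|^2=\|\e^{\pi b\hat p}\psi\|^2+\|\e^{\pi b(\hat p+\hat q)}\psi\|^2 .
\end{equation}
Indeed, $\hat p+\hat q=\e^{-\pi\ii\hat q^2}\hat p\,\e^{\pi\ii\hat q^2}$, and the functions $\Phi^{\pm1}$ and $\e^{\pm\pi\ii z^2}$ are holomorphic with at most exponential growth in the strip $-b/2\le\im z\le0$. So if one of the three norms is finite, $\psi$ continues to this strip. The three terms are then the integrals of $|\psi(x-\ii b/2)|^2$ against $|\Phi(x-\ii b/2)|^2=1+\e^{2\pi bx}$, $1$ and $\e^{2\pi bx}$, respectively.

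Put $\nabla^S_{pr}=a_{Spr}+a_S-a_{Sp}-a_{Sr}$. The four sets lie in a common cluster, so this is a self-adjoint operator. Let $E^S_{pr}=\langle\exp(2\pi b\nabla^S_{pr})\rangle\in(0,\infty]$. For $p<q<r$, the sets $S$, $Sp$, $Sq$, $Sr$, $Spq$, $Sqr$, $Spqr$ are weakly separated. With $y=y_{Sq}$, formulas \eqref{yS} and \eqref{mut} give
\begin{alignat*}{3}
\nabla^S_{pr}&=\Phi(y)^{-1}\nabla^S_{pq}\Phi(y),&\quad \nabla^S_{qr}&=\nabla^S_{pq}+y,&\quad\{\nabla^S_{pq},y\}&=1,\\
\nabla^{Sq}_{pr}&=\Phi(-y)^{-1}\nabla^{Sp}_{qr}\Phi(-y),&\quad \nabla^{Sr}_{pq}&=\nabla^{Sp}_{qr}-y,&\quad\{\nabla^{Sp}_{qr},-y\}&=1 .
\end{alignat*}
Hence \eqref{form} implies
\begin{equation}\label{add}
E^S_{pr}=E^S_{pq}+E^S_{qr},\qquad E^{Sq}_{pr}=E^{Sp}_{qr}+E^{Sr}_{pq}.
\end{equation}

Take a reduced word for the longest permutation of $[1,R]$. Each letter $s_\rho$ in it interchanges two entries $p<r$ in the positions $\rho$, $\rho+1$. Let $S$ be the set of the first $\rho-1$ entries at that moment, and give the letter the weight $E^S_{pr}$. (Classically these are the parameters of the Chamber Ansatz \cite{BFZ96}.) By \eqref{add}, the total weight of the letters $s_\rho$ is invariant under braid moves. So it is the same for all reduced words.

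For the word $(s_1\cdots s_{R-1})(s_1\cdots s_{R-2})\cdots(s_1)$, the total is $\sum_p\langle\e^{2\pi bu_{p,p+\rho}}\rangle$, which is at most $CR^{1+b^2}$ by \eqref{eu}. Every triple $(S,p,r)$ occurs in some reduced word. Thus $E^S_{pr}\le CR^{1+b^2}$, and Jensen's inequality gives (1), because $(1+b^2)/2\pi b=\eta/\pi$.

(2) Summation of (1) gives $\bar a_I\le\binom{|I|}2\Gamma$. If $I$ is not an interval, write $I=Spr$ with $p=\min I$ and $r=\max I$, and let $q$ be the smallest integer above $p$ outside $I$. By \eqref{mutL} and \eqref{L},
\[
\bar a_I\ge\bar a_{Spq}+\bar a_{Sr}-\bar a_{Sq}-C .
\]
The set $Sr$ is smaller than $I$, and $Spq$ begins with a longer interval. The lower bound follows by induction.

(3) The set $I$ is reached by mutations at subsets of $[\min I,\max I]$, along a path which depends only on $I$ up to translation. By \eqref{mutL}, $\bar a_I$ is a fixed linear combination of the numbers $\langle\LL(y_K)\rangle$ along this path. A mutation at $K$ changes each $y$-variable by fixed multiples of $y_K$ and $\LL(y_K)$. Since $|\LL(y)|\le C+|y|$, all the norms $\|y|0\rangle\|$ involved stay bounded.
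\end{proof}

\subsection{The half-layer as a sequence of mutations}

Fix $k\ge2$ and integers $0\le w_1<w_2<w_3<w_4\le R-k$ with gaps at least $k$. For $\mm\in\Z_{\ge0}^4$ with $|\mm|\le k$, put
\[
I(\mm)=\bigcup_{\mu=1}^4[w_\mu+1,w_\mu+m_\mu].
\]
When $\mm$ is understood, $[\mu]$ and $[\mu\nu]$ denote the sets $I(\mm+\mathbf e_\mu)$ and $I(\mm+\mathbf e_\mu+\mathbf e_\nu)$, where the $\mathbf e_\mu$ are the unit vectors. We write $a_\mu$ and $a_{\mu\nu}$ for their operators. For $|\mm|\le k-2$, define
\[
\Delta_{\mu\nu}=\bar a_{\mu\nu}-\bar a_\mu-\bar a_\nu,\qquad
H_1=\Delta_{14}-\Delta_{12},\qquad H_2=\Delta_{14}-\Delta_{23},\qquad H_3=\Delta_{14}-\Delta_{34}.
\]

\begin{Proposition}\label{pr:rect}
For $L,M\ge1$ with $L+M\le k$,
\[
\log\|U^\omega_{L,M}\|\ge-2\pi\sum_{\substack{m_2+m_4=L-1\\ m_1+m_3=M-1}}(t_1H_1+t_2H_2+t_3H_3)(\mm).
\]
\end{Proposition}

\begin{proof}
To the plaquette $(i,j)$ attach $\mm=(j,L-1-i,M-1-j,i)$. Then
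\begin{equation}\label{id}
\begin{gathered}
{}[1]_{ij}=[3]_{i,j+1},\qquad[4]_{ij}=[2]_{i+1,j},\\
[34]_{ij}=[14]_{i,j-1},\qquad[12]_{ij}=[14]_{i-1,j},\qquad[23]_{ij}=[14]_{i-1,j-1}.
\end{gathered}
\end{equation}
Consider the sets $[12]$, $[23]$, $[34]$, $[14]$, $[13]$ of all plaquettes, together with the $[4]_{L-1,j}$ and the $[1]_{i,M-1}$. We check that they are weakly separated. Let $(d_1,\dots,d_4)$ be the difference of the labels of two of them, the larger set coming first.
\begin{itemize}\itemsep=0pt
\item For sets of equal size, $|d_1+d_3|\le1$, so the four signs do not alternate.
\item If the smaller set is $[4]_{L-1,j}$, then $d_2\ge0\ge d_4$.
\item If the smaller set is $[1]_{i,M-1}$, then $d_3\ge0\ge d_1$.
\end{itemize}
In the last two cases the sign pattern $(+,-,+)$ does not occur as a subsequence. So the family extends to a cluster.

Starting from this cluster, visit the plaquettes in decreasing lexicographic order. At each one, mutate first $[14]\to[3]$ and then $[13]\to[2]$. By \eqref{id}, the sets required in (a) are present at each step. Call the two $y$-variables $\mathsf y$ and $\mathsf x$. Formulas \eqref{yS} and \eqref{mutL} give
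\begin{equation}\label{rec}
\begin{aligned}
\mathsf y&=a_{13}+a_4-a_1-a_{34},&\qquad a_3&=a_1+a_{34}-a_{14}+\LL(\mathsf y),\\
\mathsf x&=a_{12}+a_3-a_1-a_{23},&\qquad a_2&=a_1+a_{23}-a_{13}+\LL(\mathsf x).
\end{aligned}
\end{equation}
Modulo the operators of the starting cluster, we deduce
\begin{equation}\label{resp}
\mathsf x_{ij}\equiv\LL(\mathsf y_{ij}),\qquad
\mathsf y_{ij}\equiv\LL(\mathsf x_{i+1,j})+\sum_{l>j}\bigl(\LL(\mathsf y_{i+1,l})-\LL(\mathsf y_{il})\bigr),
\end{equation}
where terms outside the rectangle are omitted.

Use the first form of \eqref{mut} at every step. Then $\mathsf x_v=\widehat X_v$ and $\mathsf y_v=\widehat Y_v$, where $X_v$ and $Y_v$ are the linear combinations of the starting operators obtained from \eqref{rec} by dropping the terms with $\LL$. Consider a mutation with $y$-variable $y'$. Immediately after it, the bracket with $y'$ is $1$ for the new variable and $0$ for the other members of the cluster. These values propagate by the linear part of \eqref{rec}, exactly as the coefficient of $\LL(y')$ does. Hence the bracket of a later $X_v$ or $Y_v$ with an earlier one is the corresponding coefficient in \eqref{resp}. These coefficients are precisely \eqref{XY}.

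We can therefore apply Lemma~\ref{le:var} to the vacuum. By \eqref{rec} and \eqref{L},
\[
\langle\LL(-\mathsf x)+\LL(-\mathsf y)\rangle=H_1,\qquad\langle\LL(\mathsf x)+\LL(-\mathsf y)\rangle=H_2,\qquad\langle\LL(\mathsf y)\rangle=H_3,
\]
which gives the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{th:U}}

Let $\Sigma_i$ be the sum of $H_i(\mm)$ over all $|\mm|\le k-2$. Adding the inequalities in Proposition~\ref{pr:rect}, we get
\begin{equation}\label{sumU}
\sum_{L+M\le k}\log\|U^\omega_{L,M}\|\ge-2\pi(t_1\Sigma_1+t_2\Sigma_2+t_3\Sigma_3).
\end{equation}
The left-hand side does not depend on $R$ or the $w_\mu$, so we may average the right-hand side over them.

Let $\mathcal B_{\mu\nu}$ be the sum of $\bar a_{I(\mm)}$ over the $\mm$ supported in $\{\mu,\nu\}$ with $|\mm|\le k$. Let $\mathcal A_{\mu\nu\rho}$ be the sum over the $\mm$ supported in $\{\mu,\nu,\rho\}$ with $|\mm|=k$. Write $\chi_\mu$ and $\chi$ for the indicators of $m_\mu=0$ and $|\mm|=k$. The coefficient of $\bar a_{I(\mm)}$ in $\sum\Delta_{\mu\nu}$ is $\chi_\mu\chi_\nu-\chi(\chi_\mu+\chi_\nu)+2\chi-1$. Hence
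\begin{equation}\label{face}
\begin{aligned}
\Sigma_1&=\mathcal B_{23}-\mathcal B_{34}+\mathcal A_{134}-\mathcal A_{123},\\
\Sigma_2&=\mathcal B_{23}-\mathcal B_{14}+\mathcal A_{134}-\mathcal A_{123}+\mathcal A_{124}-\mathcal A_{234},\\
\Sigma_3&=\mathcal B_{23}-\mathcal B_{12}+\mathcal A_{124}-\mathcal A_{234}.
\end{aligned}
\end{equation}
Put $\mathsf c=\binom{k+2}4=\sum_{L+M\le k}LM$. Summing Proposition~\ref{pr:tr}\,(1), and using that $\bar a$ vanishes on intervals, we find
\begin{equation}\label{AB}
\mathcal B_{\mu\nu}\le\mathsf c\Gamma,\qquad\mathcal A_{\mu\nu\rho}\le\mathcal B_{\mu\nu}+\mathcal B_{\mu\rho}+\mathsf c\Gamma,
\end{equation}
for any order of the three indices.

Define $d_1=d_2=k$ and $d_{j+2}=d_{j+1}+d_j$. Take $J$ large, $R'=Jd_{J+3}$ and $R=R'+d_{J+3}+k$, so that
\[
\Gamma=\frac\eta\pi J\log\tau+O(\log J).
\]
Here and below, the constants in $O(\cdot)$ depend on $k$. For each $1\le j\le J$, give the points $w_\mu$ the gaps $(d_{j+1},d_j,d_{j+1})$ and average over $0\le w_1<R'$.

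Let $\mathcal B(d)$ and $\mathcal A(d,d')$ denote the above sums for points with the indicated gaps, averaged over a leftmost point in $[0,R')$. By Proposition~\ref{pr:tr}\,(2), shifting this range by at most $d_{j+3}$ changes an average by $O(\Gamma d_{j+3}/R')$. These errors add up to $O(1)$. Up to them, the averages of the terms in \eqref{face} are
\begin{gather*}
\mathcal A_{123}=\mathcal A(d_{j+1},d_j),\quad\mathcal A_{134}=\mathcal A(d_{j+2},d_{j+1}),\quad
\mathcal A_{234}=\mathcal A(d_j,d_{j+1}),\quad\mathcal A_{124}=\mathcal A(d_{j+1},d_{j+2}),\\
\mathcal B_{23}=\mathcal B(d_j),\qquad\mathcal B_{12}=\mathcal B_{34}=\mathcal B(d_{j+1}),\qquad\mathcal B_{14}=\mathcal B(d_{j+3}).
\end{gather*}
So the sum over $j$ telescopes. The terms at the lower end are $O(1)$ by Proposition~\ref{pr:tr}\,(3). Up to $O(1)$, the sums of the averages of $\Sigma_1$, $\Sigma_2$, $\Sigma_3$ are, respectively,
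\begin{gather*}
\mathcal A(d_{J+2},d_{J+1})-\mathcal B(d_{J+1}),\\
\bigl[\mathcal A(d_{J+2},d_{J+1})-\mathcal B(d_{J+1})-\mathcal B(d_{J+2})\bigr]+\bigl[\mathcal A(d_{J+1},d_{J+2})-\mathcal B(d_{J+3})\bigr],\\
\mathcal A(d_{J+1},d_{J+2})-\mathcal B(d_{J+1}).
\end{gather*}
By \eqref{AB}, they are at most $2\mathsf c\Gamma$, $3\mathsf c\Gamma$ and $2\mathsf c\Gamma$, up to $O(1)$. Insert this into \eqref{sumU}, divide by $J$, and let $J\to\infty$. The result is
\[
\sum_{L+M\le k}\log\|U^\omega_{L,M}\|\ge-2\eta\,\mathsf c\,(2t_1+3t_2+2t_3)\log\tau .
\]
Finally, cut each rectangle into $N\times N$ squares and $O(N(L+M))$ single plaquettes. By Lemma~\ref{le:U}, the left-hand side is at most $\mathsf cN^{-2}\log\|U^\omega_{N,N}\|+C_{N,\omega}k^3$. Divide by $\mathsf c$ and let $k\to\infty$. \qed

\section{Lower bound}\label{s:low}

\subsection{From the vertex to the center of $\TT$}

We first show that near equality in Proposition~\ref{pr:Q} spreads from one point to the real axis.

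\begin{Lemma}\label{le:spread}
Let $g$ be centered with bounded mean spin $s$. Suppose that $n^{-1}\log\|Q(w)\|\ge P_s(w)-\delta$ at a bounded point $w$ with $|\im w|\le\eta/2-d$, where $\delta\ge\delta_N$ and $d\ge N^{-1/2}$. Then
\[
n^{-1}\log\|A_g\|\ge P_s(0)-C\delta d^{-1}\log N .
\]
\end{Lemma}

\begin{proof}
By Proposition~\ref{pr:Q}, the function $v=P_s+C\delta_N-n^{-1}\log\|Q\|$ is non-negative and superharmonic on a rectangle $|\re w|<C$, $|\im w|<(1-1/N)\eta/2$. Lemma~\ref{le:pot}\,(2) gives $\min_{[-1,1]}v\le C\delta/d$. By Lemma~\ref{le:pot}\,(1), we have $v\le C\delta d^{-1}\log N$ on at least half of the interval $[-1/N,1/N]$. Now use \eqref{AQ} with $\omega=0$.
\end{proof}

\begin{Proposition}\label{pr:g}
There are boundary values $g$ with bounded mean spin $s$ such that
\[
n^{-1}\log\|A_g\|\ge P_s(0)-N^{-1/2}.
\]
\end{Proposition}

\begin{proof}
Take $\omega$ on the ray \eqref{ray} with $\varepsilon=N^{-1/3}$. Theorem~\ref{th:U} gives $\|U^\omega_{N,N}\|\ge\e^{-n(\VV(\omega)+C/N)}$. On the other hand, $\|U^\omega_{N,N}\|^2\le\int\|A_g^\omega\|^2\dd g$, where $g$ vanishes on the left and bottom sides and its other $2N-1$ values are integrated. For such $g$, we have $\|g\|_\infty\le\sum|s_v|$, so \eqref{Fb} implies
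\[
\|A^\omega_g\|_{\rm HS}\le(C/\varepsilon)^{4n}\e^{-c\varepsilon\|g\|_\infty}.
\]
Hence the region $\|g\|_\infty>N^3$ is negligible. It follows that $\|A^\omega_g\psi\|\ge\e^{-n(\VV(\omega)+C\delta_N)}$ for some $g$, which we now center, and some unit vector $\psi$.

In particular, the integral \eqref{AQ} is at least $\e^{-Cn\varepsilon}$. By Lemma~\ref{le:A} at the four points $\omega+(0,\pm c\varepsilon,\pm c\varepsilon)$, the same integral with the extra factor $\e^{cn\varepsilon(|x|+|s|)}$ is at most $\e^{Cn\varepsilon}$. So $|s|\le C$, and at least half of the integral comes from $|x|\le C$. At some such $x$,
\[
n^{-1}\log\|Q(x+\ii\omega_1)\|\ge-\VV(\omega)-2\pi\omega_2x-\pi\omega_3s-C\delta_N\ge P_s(x+\ii\omega_1)-C\delta_N,
\]
by \eqref{P}. Apply Lemma~\ref{le:spread} with $d=t_1+t_2\ge cN^{-1/3}$.
\end{proof}

\subsection{Periodic boundary conditions}

The boundary values in Proposition~\ref{pr:g} are unknown. We remove them by slicing the lattice in another direction.

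\begin{Proposition}\label{pr:0}
For the zero boundary values, $n^{-1}\log\|A_0\|\ge P_0(0)-N^{-1/3}$.
\end{Proposition}

\begin{proof}
Put $\varphi(\mu)=f(\mu,0,0)$. Take $g$ from Proposition~\ref{pr:g}, made to vanish on the left and bottom sides, so that $g(N,N)=ns$. By \eqref{f1},
\[
\Tr(A_g^*A_g)^N\ge\|A_g\|^{2N}\ge\e^{N^3(\varphi(s)-2N^{-1/2})}.
\]
The trace is the integral of $\prod W(x_0,x_1,x_2,x_3)$ over the heights on $[0,N]^3$ which equal $g(i,j)$ on the vertical walls and agree on the faces $k=0$ and $k=N$. They vanish on the axes, so \eqref{tail} applies. We can therefore fix the heights on these two faces in such a way that the remaining integral has modulus at least $\e^{N^3(\varphi(s)-CN^{-1/2})}$.

Cut the cube along the planes $i=\text{const}$ and use the symmetry $x_1\leftrightarrow x_3$. On the plane $i$, the boundary values have the form $j\,g(i,N)/N+g_i$ with $g_i$ periodic. So for $1\le i\le N-2$, the slab between the planes $i$ and $i+1$ is the operator $T_i=T_{g_i,g_{i+1}}(\mu_i,0)$, where
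\[
\mu_i=\frac{g(i+1,N)-g(i,N)}N,\qquad\sum_{i=0}^{N-1}\mu_i=Ns .
\]
The two outer slabs are vectors. By \eqref{W2}, every slab has norm at most $C_\theta^n\e^{-\theta\pi\eta n|\mu_i|}$, for any $\theta<1$.

Let $\sigma=\varphi'(s)$. Since $s$ is bounded, Lemma~\ref{le:P} and \eqref{f1} allow us to fix $\theta<1$ with $|\sigma|\le\theta\pi\eta-c$. The outer slabs then have norms at most $C^n\e^{n\sigma\mu_i}$, and we obtain
\[
\sum_{i=1}^{N-2}\bigl(n^{-1}\log\|T_i\|-\sigma\mu_i\bigr)\ge N(\varphi(s)-\sigma s)-CN^{1/2}.
\]
Hence for some $i$, with $\mu=\mu_i$,
\[
n^{-1}\log\|T_i\|\ge\varphi(s)+\sigma(\mu-s)-CN^{-1/2}\ge\varphi(\mu)-CN^{-1/2}.
\]
The last step uses the concavity of $\varphi$. The first inequality and the bound on the slabs show that $\mu$ is bounded.

Now use \eqref{TQ} with $y=0$. Both $g_i$ and $g_{i+1}$ are centered with mean spin $0$. By Proposition~\ref{pr:Q}, large $|x|$ are negligible, so there is a bounded real $x$ with
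\[
\|Q(x+\mu/2)\|\,\|Q'(x-\mu/2)\|\ge\e^{n(\varphi(\mu)-CN^{-1/2})}.
\]
Since $P_0(x+\mu/2)+P_0(x-\mu/2)\le2P_0(\mu/2)=\varphi(\mu)$, the upper bound on $Q'$ forces
\[
n^{-1}\log\|Q(x+\mu/2)\|\ge P_0(x+\mu/2)-CN^{-1/2}.
\]
Lemma~\ref{le:spread} gives the desired bound for $A_{g_i}$. Periodic boundary values are those of a gauge function, so $\|A_{g_i}\|=\|A_0\|$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{th:main}\,(2)}]
Write the heights at level $k$ in \eqref{Z} as the sum of a function vanishing on the boundary of the square and the periodic gauge function $\gamma_k(i,j)=h(i,0,k)+h(0,j,k)$. Then $\gamma_0=0$, and each other $\gamma_k$ ranges over $\R^{2N-2}$. Since $\mathcal J$ vanishes on periodic functions, $\gamma\mapsto D_\gamma$ is a unitary representation, and
\[
Z_N(0)=\int\Tr\bigl(K(\gamma_1)K(\gamma_2-\gamma_1)\cdots K(-\gamma_{N-1})\bigr)\dd\gamma_1\cdots\mathrm d\gamma_{N-1},\qquad K(\gamma)=A_0^*D_\gamma A_0 .
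\]
The function $K$ is positive definite. By \eqref{W1}, it is holomorphic for $\|\im\gamma\|_\infty\le c$, with $\|K(\gamma)\|_{\rm HS}\le\e^{Cn-c\|\gamma\|_\infty}$. So its Fourier transform $\widehat K(p)$ is a positive operator with $\|\widehat K(p)\|_{\rm HS}\le\e^{Cn-c\|p\|_\infty}$. For a unit vector $\psi$ with $\|A_0\psi\|=\|A_0\|$, we have
\[
Z_N(0)=\int\Tr\widehat K(p)^N\dd p\ge\int\langle\psi,\widehat K(p)\psi\rangle^N\dd p,\qquad\int\langle\psi,\widehat K(p)\psi\rangle\dd p=\|A_0\|^2 .
\]
At least half of the last integral comes from $\|p\|_\infty\le N^3$. Jensen's inequality on this cube gives $Z_N(0)\ge\|A_0\|^{2N}\e^{-CN^3\delta_N}$. By Proposition~\ref{pr:0} and \eqref{f1}, $f_N(0)\ge f(0)-CN^{-1/3}$. The upper bound is Proposition~\ref{pr:up}, and the minimum defining $f(0)$ is attained at $\beta_k=\pi/4$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}\,(3)}

By a box we mean a product of three compact intervals of positive length. Call a box \emph{good} if, for some $c>0$ and all large $N$, the inequality $f_N\ge f-N^{-c}$ holds on it outside a set of measure $\exp(-N^c)$. By the Borel--Cantelli lemma and the upper bound, it suffices to show that every point of $\R^3$ is interior to a good box.

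Let $B\subset\Omega$ be a box which contains, for each large $N$, a point with $f_N\ge f-N^{-c}$. Consider a segment of $B$ parallel to the first or second axis. By Lemma~\ref{le:fh} and Proposition~\ref{pr:up}, the function
\[
v=\hat f+C\delta_N-f_N
\]
is non-negative and superharmonic on a complex neighbourhood of the segment, whose size depends only on $B$. The same applies to the third axis after the exchange $\lambda_1\leftrightarrow\lambda_3$. Apply Lemma~\ref{le:pot}\,(1) along the three axes in succession, each time with $r$ equal to a small power of $N$. Fubini's theorem shows that $B$ is good.

By part (2), a box in $\Omega$ containing $0$ is good. A box in $\Omega$ whose interior meets that of a good box is good as well. Since $\Omega$ is connected, all boxes in $\Omega$ are good.

Now take any $\lambda^*\in\R^3$. By Lemma~\ref{le:Om}, there is a box $B_1\times B'\subset\Omega$ with $(\lambda_2^*,\lambda_3^*)$ interior to $B'$. Put $\varepsilon=N^{-c}$ with $c$ small. For $(\lambda_2,\lambda_3)\in B'$ outside a set of measure $C\exp(-N^c)$, we have $v\le\varepsilon$ at some point of $B_1$. Fix such a pair and regard $v$ as a function of $\lambda_1$. By Lemma~\ref{le:pot}\,(1), $v\le C\varepsilon$ at some point of a fixed segment slightly above $B_1$.

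By Lemma~\ref{le:fh}, $v$ is superharmonic on a rectangle $|\re\lambda_1|<C$, $0<\im\lambda_1<\kappa$. Let $d=\varepsilon^{2/3}$ and let $\mu$ be real with $|\mu-\lambda_1^*|\le1$. By Lemma~\ref{le:pot}\,(2), the disc $|\lambda_1-\mu-\ii d|\le d/2$ contains a point with $v\le C\varepsilon/d=C\varepsilon^{1/3}$. Since $\hat f$ is $\frac12$-H\"older, the function
\[
f(\mu,\lambda_2,\lambda_3)+C\varepsilon^{1/3}-f_N(\lambda_1,\lambda_2,\lambda_3)
\]
is non-negative and superharmonic on the whole disc $|\lambda_1-\mu|<3d$, and is $O(\varepsilon^{1/3})$ at that point. Apply Lemma~\ref{le:pot}\,(1), rescaled by $d$, with $r=\varepsilon^{-1/6}$. It gives $f_N\ge f-C\varepsilon^{1/6}$ on $[\mu-d,\mu+d]$, outside a fraction $C\exp(-c\varepsilon^{-1/6})$ of this interval. Covering $[\lambda_1^*-1,\lambda_1^*+1]$ by such intervals, we conclude that its product with $B'$ is good. \qed

\appendix

\section{Relation to the modular $\mathcal R$}\label{ap:R}

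For $\mathcal C_1=\dots=\mathcal C_8=0$, the matrix element in \cite[Theorem~6.1]{IKSTY} is $\delta(x_1+x_2-x_1'-x_2')\,\delta(x_2+x_3-x_2'-x_3')$ times
\[
\e^{\pi\ii x_1'x_3'-\pi\eta(x_1'+x_3'-x_2)}\int_\R\e^{-2\pi\ii z(x_2+\ii\eta)}
\frac{\Phi\bigl(z+\frac{x_1-x_3+\ii\eta}2\bigr)\Phi\bigl(z+\frac{x_3-x_1+\ii\eta}2\bigr)}
{\Phi\bigl(z+\frac{x_1+x_3-\ii\eta}2\bigr)\Phi\bigl(z-\frac{x_1'+x_3'+\ii\eta}2\bigr)}\dd z .
\]
Put $x_0=x_1'-x_1$ and $\bar x_i=(x_i+x_i')/2$. Express the four dilogarithms through $\phi$ by \eqref{phi} and \eqref{Pp}, and shift $z$ by $x_0/4$. The expression becomes
\[
\exp\Bigl(\frac{\pi\ii}4\sum_{i=1}^3\bigl(x_i'^{\,2}-x_i^2\bigr)-\pi\eta(\bar x_1-\bar x_2+\bar x_3)\Bigr)\,W(x_0,\bar x_1,-\bar x_2,\bar x_3).
\]
Take the spins in the three directions to be $\lambda_1+\partial_2\partial_3h$, $-\lambda_2-\partial_1\partial_3h$ and $\lambda_3+\partial_1\partial_2h$. Then the two conservation laws hold identically. On the periodic lattice the quadratic phases cancel, and the partition function formed with $\mathcal R$ is $\e^{-\pi\eta(\lambda_1+\lambda_2+\lambda_3)N^3}Z_N(\lambda)$.

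\section{Two estimates for superharmonic functions}\label{ap:pot}

The following are standard forms of Cartan's estimate and of the boundary point lemma. See \cite{Ra95} for the background.

\begin{Lemma}\label{le:pot}
Let $v\ge0$ be superharmonic on a bounded plane domain $\mathcal O$, and let $\mathcal I\subset\mathcal O$ be a compact segment.
\begin{itemize}\itemsep=0pt
\item[$(1)$] If $v\le\varepsilon$ at some point of a fixed compact subset of $\mathcal O$, then the set $\{v>r\varepsilon\}\cap\mathcal I$ has length at most $C\e^{-cr}$ for all $r>0$.
\item[$(2)$] Let $\mathcal O$ be a rectangle, and let $w$ be at distance $d$ from its boundary and bounded away from its corners. Then
\[
\min_{\mathcal I}v\le Cd^{-1}v(w),\qquad\min_{|z-w|\le d/2}v(z)\le Cd^{-1}\min_{\mathcal I}v .
\]
\end{itemize}
The constants depend only on the geometry.
\end{Lemma}

\begin{proof}
(1) Let $\nu$ be the Riesz measure of $v$, restricted to a connected, relatively compact neighbourhood of $\mathcal I$ and of the compact set. The Riesz decomposition and Harnack's inequality show that $\nu$ has mass at most $C\varepsilon$, and that
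\[
v(z)\le C\varepsilon+\int\log^+|z-\zeta|^{-1}\dd\nu(\zeta)\qquad(z\in\mathcal I).
\]
By Jensen's inequality, $\int_{\mathcal I}\e^{cv/\varepsilon}\le C$.

(2) Near a side of a rectangle, the Green function with a fixed pole is comparable to the distance to that side. So the harmonic measure of $\mathcal I$ seen from $w$, and that of the disc $|z-w|\le d/2$ seen from $\mathcal I$, are both at least $cd$. The minimum principle gives the two inequalities.
\end{proof}

\begin{thebibliography}{99}\small\itemsep=0pt
\bibitem{B86} Baxter R.J., The Yang--Baxter equations and the Zamolodchikov model, \textit{Physica D} \textbf{18} (1986), 321--347.
\bibitem{BB93} Bazhanov V.V., Baxter R.J., Star-triangle relation for a three-dimensional model, \textit{J. Stat. Phys.} \textbf{71} (1993), 839--864, arXiv:hep-th/9212050.
\bibitem{BKMS} Bazhanov V.V., Kashaev R.M., Mangazeev V.V., Sergeev S.M., Quantum dilogarithms and new integrable lattice models in three dimensions, arXiv:2512.23338.
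\bibitem{BMS08} Bazhanov V.V., Mangazeev V.V., Sergeev S.M., Quantum geometry of three-dimensional lattices, \textit{J. Stat. Mech.} (2008), P07004, arXiv:0801.0129.
\bibitem{BFZ96} Berenstein A., Fomin S., Zelevinsky A., Parametrizations of canonical bases and totally positive matrices, \textit{Adv. Math.} \textbf{122} (1996), 49--149.
\bibitem{BZ05} Berenstein A., Zelevinsky A., Quantum cluster algebras, \textit{Adv. Math.} \textbf{195} (2005), 405--455.
\bibitem{CKP01} Cohn H., Kenyon R., Propp J., A variational principle for domino tilings, \textit{J. Amer. Math. Soc.} \textbf{14} (2001), 297--346.
\bibitem{DS11} Duplantier B., Sheffield S., Liouville quantum gravity and KPZ, \textit{Invent. Math.} \textbf{185} (2011), 333--393.
\bibitem{FKV01} Faddeev L.D., Kashaev R.M., Volkov A.Yu., Strongly coupled quantum discrete Liouville theory.~I, \textit{Comm. Math. Phys.} \textbf{219} (2001), 199--219.
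\bibitem{FV93} Faddeev L.D., Volkov A.Yu., Abelian current algebra and the Virasoro algebra on the lattice, \textit{Phys. Lett. B} \textbf{315} (1993), 311--318.
\bibitem{FG09} Fock V.V., Goncharov A.B., The quantum dilogarithm and representations of quantum cluster varieties, \textit{Invent. Math.} \textbf{175} (2009), 223--286.
\bibitem{IKSTY} Inoue R., Kuniba A., Sun X., Terashima Y., Yagi J., Solutions of tetrahedron equation from quantum cluster algebra associated with symmetric butterfly quiver, \textit{SIGMA} \textbf{20} (2024), 113, arXiv:2403.08814.
\bibitem{KN11} Kashaev R.M., Nakanishi T., Classical and quantum dilogarithm identities, \textit{SIGMA} \textbf{7} (2011), 102, arXiv:1104.4630.
\bibitem{LZ98} Leclerc B., Zelevinsky A., Quasicommuting families of quantum Pl\"ucker coordinates, \textit{Amer. Math. Soc. Transl. Ser.~2} \textbf{181} (1998), 85--108.
\bibitem{OPS15} Oh S., Postnikov A., Speyer D.E., Weak separation and plabic graphs, \textit{Proc. Lond. Math. Soc.} \textbf{110} (2015), 721--754, arXiv:1109.4434.
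\bibitem{OS17} Oh S., Speyer D.E., Links in the complex of weakly separated collections, \textit{J. Comb.} \textbf{8} (2017), 581--592, arXiv:1405.5191.
\bibitem{Ra95} Ransford T., \textit{Potential theory in the complex plane}, Cambridge University Press, 1995.
\bibitem{R94} Rivin I., Euclidean structures on simplicial surfaces and hyperbolic volume, \textit{Ann. of Math.} \textbf{139} (1994), 553--580.
\bibitem{Sc06} Scott J.S., Grassmannians and cluster algebras, \textit{Proc. London Math. Soc.} \textbf{92} (2006), 345--380.
\bibitem{S09} Sergeev S.M., Classical integrable field theories in discrete $2+1$ dimensional space-time, arXiv:0902.4265.
\bibitem{Z80} Zamolodchikov A.B., Tetrahedra equations and integrable systems in three-dimensional space, \textit{Soviet Phys. JETP} \textbf{52} (1980), 325--336.
\end{thebibliography}

\end{document}
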